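\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ob}{\overline{\theta}}
\newcommand{\oJ}{\overline{J}}
\newcommand{\ou}{\overline{u}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\title{Non-uniqueness for ideal magnetohydrodynamics\\
in classes of functions of bounded $p$-variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the compressible ideal MHD equations admit two energy-conserving solutions
with the same initial datum, both H\"older continuous with every exponent below $1$ and of
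bounded $p$-variation for every $p>1$. They are plane waves, arbitrarily close to any
uniform state in which the Alfv\'en speed exceeds the sound speed. The result follows from
a criterion for $n\times n$ systems of conservation laws, which also applies to Maxwell's
equations in a Kerr medium, to elastic strings, and to an open set of $3\times3$ systems.
\end{abstract}

\tableofcontents

\section{Introduction}

The uniqueness theory of hyperbolic conservation laws rests on two results. When there is
a strictly convex entropy, a Lipschitz solution is the only bounded entropy solution with
its initial datum \cite{Dafermos,DiPerna}. In one space dimension, admissible solutions of
small total variation are unique \cite{BDL,BG}. It is natural to ask whether, for the
systems of continuum physics, these statements survive a small loss of regularity.

We answer this question negatively for ideal magnetohydrodynamics:
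\begin{equation}\label{MHD}
\begin{gathered}
\rho_t+\operatorname{div}(\rho\mathbf v)=0,\qquad
\mathbf B_t=\operatorname{curl}(\mathbf v\times\mathbf B),\qquad
\operatorname{div}\mathbf B=0,\\
(\rho\mathbf v)_t+\operatorname{div}(\rho\mathbf v\otimes\mathbf v-\mathbf B\otimes\mathbf B)
 +\nabla\big(P+\tfrac12|\mathbf B|^2\big)=0,\\
\mathcal E_t+\operatorname{div}\Big(\big(\mathcal E+P+\tfrac12|\mathbf B|^2\big)\mathbf v
 -(\mathbf v\cdot\mathbf B)\mathbf B\Big)=0,
\end{gathered}
\end{equation}
where $\mathcal E=\frac12\rho|\mathbf v|^2+\frac{P}{\gamma-1}+\frac12|\mathbf B|^2$ and
$\gamma>1$. Our solutions depend on $t$ and on one space variable $x$. We measure their
regularity by H\"older norms and by the $p$-variation
\[
V_p(z)=\sup_{x_0<\dots<x_k}\Big(\sum_i|z(x_{i+1})-z(x_i)|^p\Big)^{1/p}.
\]

\begin{definition}
A function $u$ on $[0,1]\times\R$ is a \emph{conservative solution} if it is a uniform
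limit of classical solutions. It is \emph{almost Lipschitz} if it belongs to
$C^\beta([0,1]\times\R)$ for all $\beta<1$, satisfies $\sup_tV_q(u(t))<\infty$ for all
$q>1$, and is locally Lipschitz outside one straight line. We write
$\|u\|_{\alpha,p}=\|u\|_{C^\alpha([0,1]\times\R)}+\sup_tV_p(u(t))$.
\end{definition}

A conservative solution is a weak solution without shocks, and it satisfies every entropy
inequality with equality.

\begin{theorem}\label{T:MHD}
Let $u_*$ be the uniform state $\rho=\rho_*>0$, $P=P_*>0$, $\mathbf v=0$,
$\mathbf B=(b,0,0)$, and assume $b^2>\gamma P_*$. Let $0<\alpha<1$, $p>1$ and $\delta>0$.
Then \eqref{MHD} has two distinct almost Lipschitz conservative solutions
$u^\flat,u^\sharp$, depending only on $(t,x_1)$, with the same initial datum. Both have
constant specific entropy, are equal to $u_*$ for large $|x_1|$, and satisfy
$\|u-u_*\|_{\alpha,p}\le\delta$.
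\end{theorem}

We deduce this from a statement on general systems
\begin{equation}\label{SCL}
u_t+f(u)_x=0,\qquad u\in\R^n,\quad n\ge3,
\end{equation}
with $f$ smooth and strictly hyperbolic near a state $u_*$. Let $\lambda_j,r_j,\ell_j$ be
the eigenvalues and the right and left eigenvectors of $Df$, with
$\ell_j\cdot r_k=\delta_{jk}$. The eigenvalue $\lambda_n$ is the largest one; the others
may be numbered in any order. For $j,k<n$ we set $d_j=(\lambda_n-\lambda_j)^{-1}$ and, at
$u_*$,
\begin{equation}\label{defN}
N_{jk}=\frac{\ell_j\cdot D^2f(r_n,r_k)}{\lambda_j-\lambda_k}\quad(j\ne k),\qquad N_{jj}=0.
\end{equation}
We assume that the following holds at $u_*$, for some numbering and some normalization of
the eigenvectors.
\begin{itemize}
\item[\bf(D1)] $r_n\cdot\nabla\lambda_n=0$ and $r_1\cdot\nabla\lambda_1\ne0$.
\item[\bf(D2)] $N_{12}=N_{21}=:g>0$; $N_{1k}=N_{k1}=0$ for $k\ge3$; $N_{jk}=-N_{kj}$ for
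$j,k\ge2$.
\item[\bf(D3)] If $k\ge3$ and $N_{2k}\neq0$, then $(d_2-d_k)/(d_1-d_2)$ is not an odd
integer.
\end{itemize}
In physical terms, a wave of the fastest family can decay into waves of families $1$ and
$2$.

\begin{theorem}\label{T:main}
Assume {\rm(D1)--(D3)}. Let $0<\alpha<1$, $p>1$ and $\delta>0$. Then \eqref{SCL} has two
distinct almost Lipschitz conservative solutions $u^\flat,u^\sharp$ with the same initial
datum. Both are equal to $u_*$ for large $|x|$ and satisfy
$\|u-u_*\|_{\alpha,p}\le\delta$. The solution $u^\flat$ takes its values in the integral
curve of $r_n$ through $u_*$, whereas $u^\sharp$ leaves this curve at arbitrarily small
times.
\end{theorem}

\begin{remark}\label{R:other}
Theorem~\ref{T:main} applies to plane waves in a Kerr medium, and to elastic strings
whose tension $T$ satisfies $0<T'(r)<T(r)/r$ and $T''(r)\ne0$ at the reference stretch
$r$. In both cases there are infinitely many solutions.
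\end{remark}

\begin{remark}\label{R:3}
The set of $3\times3$ fluxes satisfying {\rm(D1)--(D3)} at some state has non-empty
interior for the $C^2$ topology.
\end{remark}

The ranges $\alpha<1$ and $p>1$ are optimal, by the two uniqueness results recalled above.
We make no claim when $b^2\le\gamma P_*$, and in particular none for the Euler equations.

\medskip\noindent{\bf Previous works.}
On the side of uniqueness, Bressan, Marconi and Vaidya \cite{BMV} and Cheng, Faile and
Krupa \cite{CFK} go below $BV$ for genuinely nonlinear $2\times2$ systems; the latter
reach small data in any $H^s$, $s>0$, within the Glimm--Lax class. Ghoshal, Jana and
Koumatos \cite{GJK} treat Besov solutions of exponent larger than $1/2$ under a one-sided
bound.

Non-uniqueness has been obtained by convex integration, at much lower regularity. In one
dimension, Chen, Vasseur and Yu \cite{CVY} construct continuous solutions, with no entropy
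condition. Krupa \cite{Krupa} constructs bounded entropy solutions of a $p$-system with a
specially designed pressure, and asks what happens for more regular solutions. For the
multidimensional compressible Euler equations, Giri and Kwon \cite{GK} reach the H\"older
exponents below $1/7$ with the entropy inequality, and Mao and Qu \cite{MQ} those below
$1/3$ without it. For incompressible MHD, see \cite{FLS,EPP}, where energy is not
conserved. We know of no earlier non-uniqueness result for \eqref{MHD} above the exponent
$1/3$.

The instability that we use is the parametric decay of Alfv\'en waves, found by Galeev and
Oraevskii \cite{GO}. Three-wave resonances in conservation laws were studied by Majda and
Rosales \cite{MR}. Joly, M\'etivier and Rauch \cite{JMR} and R.~Young \cite{RYoung} showed
that they destroy a priori bounds, and Glass \cite{Glass} observed that Young's example
rules out $V_p$ estimates for $n\geq 3$. These works do not produce two solutions for one
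datum. The idea of creating a solution from nothing, through episodes accumulating at the
initial time, is classical for linear equations \cite{CJS}; it appears as an inverse
cascade for the Navier--Stokes equations in \cite{CP}.

\medskip\noindent{\bf Ideas of proof.}
The datum is a train of packets of the fastest family, which we call \emph{pumps}. They
accumulate at the front of the train. Each pump has a small $p$-variation and a large
total variation. The solution $u^\flat$ is the corresponding simple wave. In $u^\sharp$, a
small signal carried by the slower families falls back through all the pumps.

A pump of frequency $K$ amplifies the part of the signal which resonates with it. The
output is useless for the next pump, whose frequency is much lower. But in the gap between
the two pumps, the genuine nonlinearity of family $1$ produces a low-frequency wave
proportional to the \emph{energy} of the signal. This wave cannot vanish, and it is the
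seed for the next pump. Since the pumps are the fastest waves, the signal never returns to
a pump that it has crossed.

The seed is far smaller than the signal that produces it, and the gain is larger than any
power of $K$. A Gronwall estimate in terms of total variation is therefore useless. We use
instead two devices resembling those by which Glass \cite{Glass} estimates $p$-variations for
$2\times2$ systems. First, we \emph{preamplify} the signal, that is, we weight it by the
amplification that still lies ahead of it. Second, we discard the remaining oscillatory
interactions with the Love--Young inequality. In \cite{Glass} these devices show that
amplification stays bounded. Here they isolate the one interaction that does amplify. We
borrow the term ``preamplification'' and the use of the Love--Young inequality from \cite{Glass}.

\medskip\noindent{\bf Structure of the paper.}
Section~\ref{S:prelim} collects preliminary facts. The pumps and the equation of the
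signal are introduced in Section~\ref{S:ingr}, and Theorem~\ref{T:main} is proved in
Section~\ref{S:proof}. Section~\ref{S:appl} contains the applications. Two computational
lemmas are proved in the Appendix.

\medskip\noindent{\bf General notation.}
Constants in $O(\cdot)$ and $\lesssim$ depend only on $f$. The frequency $K$ is always
larger than a threshold depending only on $f$, and $o(1)$ refers to $K\to\infty$. We write
$K^{c+}$ for a quantity bounded by $C_\kappa K^{c+\kappa}$ for every $\kappa>0$. The norms
$\|\cdot\|$ and $\|\cdot\|_1$ are the $L^2$ and $L^1$ norms \emph{in the time variable},
over $(0,1)$ unless otherwise stated.

\section{Preliminary material}\label{S:prelim}

\subsection{Functions of bounded $p$-variation}

The definition of $V_p$ gives
\begin{equation}\label{interp}
V_p(z)\le(2\sup|z|)^{1-1/p}\,V_1(z)^{1/p}.
\end{equation}
We use the Love--Young inequality in the following form.

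\begin{proposition}[L.~C.~Young \cite{LCYoung}]\label{P:LY}
Let $1\le p<2$. For complex $C^1$ functions $z,H$ on a compact interval,
$\big|\int z\,dH\big|\le C_p\big(\sup|z|+V_p(z)\big)V_p(H)$.
\end{proposition}

\subsection{A smoothing operator}

Let $\Omega\ge1$. For functions on $(0,1)$ and $j\ge1$ we set
\[
S_jz(t)=\int_0^t\frac{\Omega^js^{j-1}}{(j-1)!}e^{-\Omega s}z(t-s)\,ds,
\qquad S_0=\mathrm{Id},\qquad S=S_{20}.
\]
Thus $S$ retains the frequencies below $\Omega$.

\begin{lemma}\label{L:S}
Let $z$ be smooth on $[0,1]$ with $z(0)=0$, and let $1\le j\le20$.
\begin{enumerate}
\item[\rm(i)] $\|S_jz\|\le\|S_{j-1}z\|$ and $S_jz'=(S_jz)'=\Omega(S_{j-1}z-S_jz)$.
\item[\rm(ii)] $\|S_jz\|+\Omega^{-1}\|S_jz'\|\lesssim\Omega^{1/2}\|z\|_1$ if $j\ge2$.
\item[\rm(iii)] $\|S_j(tz)'-(tS_jz)'\|\lesssim\|S_jz\|$.
\item[\rm(iv)] $\big\|\int_0^tz\big\|\lesssim\|Sz\|+\Omega^{-1}\|z\|$.
\item[\rm(v)] If $\Psi$ is smooth and vanishes near $t=1$, then
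$\big|\int_0^1\Psi z\big|\lesssim\|Sz\|\sum_{i\le20}\Omega^{-i}\|\Psi^{(i)}\|$.
\end{enumerate}
\end{lemma}

\subsection{Characteristic coordinates}

After a translation of $u$ and a change of frame, we assume $u_*=0$, $f(0)=0$ and
$\lambda_n(0)=0$. We write $\lambda=\lambda_n$. Let $\ou(\theta)$ solve
$\ou'=r_n(\ou)$, $\ou(0)=0$. A quantity evaluated at $\ou(\theta)$ is written
$\ell_j(\theta)$, $d_j(\theta)$, and so on; without argument, $d_j$ means $d_j(0)$. We
normalize the eigenvectors away from $0$ so that $\ell_j'(0)\cdot r_j(0)=0$ for $j<n$, and
we put
\[
D(\theta)=\operatorname{diag}(d_j(\theta))_{j<n},\qquad D=D(0),\qquad
N(\theta)=\big(\ell_j'(\theta)\cdot r_k(\theta)\big)_{j,k<n}.
\]
Differentiating $\ell_jDf=\lambda_j\ell_j$ shows that $N(0)$ is the matrix $N$ of
\eqref{defN}. By (D2), its symmetric part has norm $g$.

We use coordinates $(y,\theta)\in\R^{n-1}\times\R$ near $u=0$. The functions $y_j$ are
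constant along the integral curves of $r_n$, with $y(0)=0$ and
$\nabla y_j(0)=\ell_j(0)/d_j$. The function $\theta$ is defined by
$\ell_n(\theta)\cdot(u-\ou(\theta))=0$. The curve $\ou$ is the set $\{y=0\}$.

For a classical solution, define $X(t,\zeta)$ by $X_t=\lambda(u(t,X))$ and
$X(0,\zeta)=-\zeta$, and let $J=-X_\zeta>0$. The variable $\zeta$ measures the distance
behind the front. We recall two standard facts \cite[Chapter IV]{Hormander}. A smooth
solution with compactly supported datum can be continued as long as it stays near $0$ and
its $C^1$ norm stays bounded. Moreover, since $\lambda$ is the largest speed, the solution
in $\{\zeta\le\zeta_0\}$ depends only on the datum on $\{x\ge-\zeta_0\}$. We call the
latter property \emph{causality}.

From now on $\partial_t$ is taken at fixed $\zeta$. System \eqref{SCL} becomes
\begin{equation}\label{cons}
(Ju)_t+\big(\lambda(u)u-f(u)\big)_\zeta=0,\qquad J_t=-\lambda(u)_\zeta ,
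\end{equation}
or equivalently
\begin{equation}\label{char}
\ell_j(u)\cdot u_\zeta=-Jd_j(u)\,\ell_j(u)\cdot u_t\quad(j<n),\qquad\ell_n(u)\cdot u_t=0.
\end{equation}
Each $\nabla y_i$ is a combination of the $\ell_j$ with $j<n$, and $\nabla\theta$ is
parallel to $\ell_n$ on $\{y=0\}$. Hence
\begin{equation}\label{yeq}
y_\zeta+JB(u)y_t=0,\qquad|\theta_t|\lesssim|y|\,|y_t|,
\end{equation}
where the matrix $B(u)$ has the eigenvalues $d_j(u)$ and $B(0)=D$. We regard \eqref{yeq}
as an evolution equation in $\zeta$. We fix $a\in(0,\frac12)$ such that
$4a<d_j<1/(4a)$ for all $j<n$.

\section{Main ingredients}\label{S:ingr}

\subsection{Scales and pumps}

To a large frequency $K$ we associate
\begin{gather*}
K_+=e^{(\log K)^2},\qquad K_-=e^{\sqrt{\log K}},\qquad L=K_-^{-2},\qquad A=K^{-10},
\qquad\Omega=K^{11/10},\\
\Gamma=\log^3K,\qquad\eta=\log^{-4}K,\qquad h=\frac\pi K,\qquad
\varepsilon=\frac{\Gamma h}L,\qquad\Lambda=\frac{\log^8K}L,\qquad
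m_*=\Big\lfloor\frac Lh\Big\rfloor.
\end{gather*}
A subscript $\pm$ denotes the same quantity computed from $K_\pm$. Note that
$(K_+)_-=K$, that $L_+=K^{-2}$, and that $K_+$ exceeds every power of $K$. The quantities
$1/L$, $\Lambda$ and $\Omega_-$ are all $K^{0+}$. We write $S$ for the smoothing operator
with parameter $\Omega$, and $S_j^-$, $S^-$ for those with parameter $\Omega_-$.

Fix $\psi\in C_c^\infty((0,1))$, equal to $1$ on $[\eta,1-\eta]$, monotone on each of the
two remaining intervals, with $|\psi^{(i)}|\lesssim\eta^{-i}$ for $i=1,2$. A
\emph{$K$-pump} with sign $s=\pm1$ and $m$ bumps, $0\le m\le m_*$, is the function
\[
\ob(\zeta)=s\,\varepsilon\sum_{j=0}^{m-1}(-1)^j\psi\Big(\frac{\zeta-L}h-j\Big).
\]
It is supported in $[L,\zeta_m]\subset[L,2L]$, where $\zeta_m=L+mh$, and
\begin{equation}\label{pump}
|\ob|\le\varepsilon=K^{-1+},\qquad|\ob'|\le\Lambda,\qquad|\ob''|\le K^{1+},\qquad
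\int|\ob'|=2m\varepsilon\le2\Gamma,\qquad\Big|\int_0^\zeta\ob\Big|\le\varepsilon h.
\end{equation}

\begin{lemma}\label{L:res}
One has $\ob'(\zeta)e^{\pm iK(\zeta-L)}=s|\ob'(\zeta)|(1+O(\eta))$. If $\kappa$ is a fixed
real number which is not an odd integer, then
$H(\zeta)=\int_0^\zeta\ob'(\xi)e^{i\kappa K\xi}d\xi$ satisfies $V_{3/2}(H)\le K^{-1/3+}$.
\end{lemma}

\begin{proof}
The function $\ob'$ is supported within distance $\eta h$ of the points $L+jh$, and has
the sign $s(-1)^j$ there. This gives the first claim. The contributions of the successive
bumps to $H$ have size $O(\varepsilon)$ and form a geometric sequence of ratio
$-e^{i\pi\kappa}\ne1$. Hence $\sup|H|\lesssim\varepsilon$. Since $V_1(H)\le2\Gamma$, we
conclude by \eqref{interp}.
\end{proof}

\subsection{The equation of the signal}

Let $\zeta_+=2L_+$. Consider a classical solution whose datum is $\ou(\ob(-x))$ for
$x\le-\zeta_+$, where $\ob$ is a $K$-pump. For $\zeta\ge\zeta_+$ we compare it with the
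pure simple wave, whose Jacobian is
\[
\oJ=1-t\mu,\qquad\mu(\zeta)=\partial_\zeta\big[\lambda(\ob(\zeta))\big].
\]
By (D1), $|\mu|\lesssim\varepsilon\Lambda=K^{-1+}$. We define
\[
v=u-\ou(\ob),\qquad
\varphi_j=\ell_j(\ob)\cdot\big(\lambda(u)v-f(u)+f(\ou(\ob))\big)\quad(j<n),
\qquad Y=\int_0^ty .
\]
The vector $\varphi$ is the flux of the signal through the characteristic $\zeta=$ const.

\begin{lemma}\label{L:line}
Fix $\zeta\ge\zeta_+$ and $T\le1$, and suppose that $|y_t(\cdot,\zeta)|\le\fc\le K^{-5}$
on $[0,T]$. Then, on this segment,
\begin{gather}
|y|+|v|+|v_t|\lesssim\fc,\qquad|v_\zeta|+|J-\oJ|+|J_t+\mu|\lesssim\Lambda\fc,\label{line1}\\
\varphi=G_0(\ob)y+O(\fc^2),\qquad\varphi=O(\fc^4)\ \text{ where }y=0,\label{line2}
\end{gather}
for a smooth matrix $G_0$ with $G_0(0)=I$. Moreover
\begin{equation}\label{phi}
\varphi_\zeta+\big(\oJ D(\ob)\varphi\big)_t=\ob'N(\ob)\varphi+q_t+\ob'\tilde q,
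\end{equation}
where $\varphi,q,\tilde q$ vanish at $t=0$ and
\begin{equation}\label{qbd}
|q|+|\tilde q|\lesssim|y|^2+\Lambda|Y||y|+\Lambda\fc^3,\qquad
|q_t|+|\ob'\tilde q|\lesssim\Lambda\fc^2.
\end{equation}
If $\zeta\le L$, then $q=\mathfrak q(y)+O(\Lambda\fc^3)$ for a fixed quadratic map
$\mathfrak q$. The coefficient of $y_1^2$ in $\mathfrak q_1$ is
$-\frac12d_1^3\,r_1\cdot\nabla\lambda_1(0)\ne0$.
\end{lemma}

\subsection{The preamplification factor}

Suppose that $\Psi$ vanishes at $t=0$ and solves
$\Psi_\zeta+(\oJ D(\ob)\Psi)_t=\ob'N\Psi+R$ for $0<t<T$. All speeds are positive, so the
boundary term at $t=T$ has a favourable sign. In $L^2(0,T)$ we obtain
\begin{equation}\label{energy}
\frac d{d\zeta}\|\Psi\|\le\big(g|\ob'|+K^{-1+}\big)\|\Psi\|+\|R\|.
\end{equation}
If the term $\ob'N\Psi$ is absent, so is $g|\ob'|$. The amplification that lies ahead of a
signal at $\zeta$ is therefore at most $\exp(g\int_\zeta^\infty|\ob'|)$. Normalizing this
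quantity at the entrance of the pump gives the \emph{preamplification factor}
\[
\cM(\zeta)=\exp\Big(-g\int_0^\zeta|\ob'|\Big).
\]
Finally, we measure the signal by the non-decreasing functions
\[
\fn(\zeta)=A_++\sup_{[\zeta_+,\zeta]}\|\varphi\|,\qquad
\fc(\zeta)=\sup_{[\zeta_+,\zeta]}\sup_t|y_t|,\qquad
\fs(\zeta)=\sup_{[\zeta_+,\zeta]}\|S\varphi\|.
\]

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection{Structure of the proof and induction hypothesis}

The induction runs from high frequencies to low frequencies.

\medskip\noindent{\bf Assumption $H(K)$.}
The datum is smooth, compactly supported and vanishes for $x\le-2L$. The classical
solution exists on $[0,1]\times\R$. On the characteristic $\zeta=2L$, with $\varphi$
computed for $\ob=0$,
\begin{gather}
\operatorname{supp}y\subset[2aL,2L/a],\qquad|y_t|\le K^2A,\label{H1}\\
\|\varphi\|\le2A,\qquad\|\varphi_1\|\ge A/2,\label{H2}\\
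\|S^-\varphi\|\le K_-^{3/5}A^2.\label{H3}
\end{gather}
Thus the signal has size $A$, a fixed share of it is in family $1$, and its low
frequencies are quadratically small.

\begin{proposition}\label{P:ind}
Let $u_0$ satisfy $H(K_+)$. There is a $K$-pump $\ob$ such that the datum
$u_0(x)+\ou(\ob(-x))$ satisfies $H(K)$. For $\zeta\ge2L_+$, the corresponding solution
satisfies $\frac12\le J\le2$ and $|v|+|v_t|+|v_\zeta|\le K^{-7}$, and $v=0$ for
$\zeta\ge1/a$.
\end{proposition}

In the next three subsections $u_0$ is fixed, and we write $E=A_+^2$. We denote by $u^m$
the solution obtained with a pump of $m$ bumps; its sign will be chosen later. By
causality, $u^m$ and $u^{m+1}$ coincide for $\zeta\le\zeta_m$, and on $\zeta=\zeta_+$ they
satisfy the estimates of $H(K_+)$.

\subsection{Local estimates: adding one bump}

In this subsection norms are taken over $(0,T)$, where $T\le1$ is smaller than the
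lifespan of $u^m$.

\begin{lemma}\label{L:C1}
As long as $\fn(\zeta)\le4A$, one has
$\operatorname{supp}y(\cdot,\zeta)\subset[a\zeta,\zeta/a]$ and
\begin{equation}\label{cbd}
\fc\le K^2A,\qquad\fc^2\lesssim K^{-6}\fn,\qquad\fc^3\lesssim K^{-5}\fn^2 .
\end{equation}
\end{lemma}

\begin{proof}
By continuity in $\zeta$ we may assume $\fc\le K^{-5}$. Lemma~\ref{L:line} then gives
\[
JB(u)=D+O(K^{-1+}),\qquad(JB(u))_t=O(K^{-1+}).
\]
The speeds in \eqref{yeq} lie in $(a,1/a)$, which proves the statement on the support. In
particular we need only consider $\zeta\le1/a$.

Let $b_j(u)$ be a left eigenvector of $B(u)$, equal at $u=0$ to the $j$-th basis vector.
After multiplying it by an exponential of $\theta$, we may assume that the $j$-th
component of its derivative along $r_n$ vanishes at $0$. Put
$\partial_j=\partial_\zeta+Jd_j(u)\partial_t$. By \eqref{line1},
$\partial_ju=\ob'r_n(0)+O(K^{-1+})$. Differentiating \eqref{yeq} in $t$, we get, for some
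constants $c_{jk}$,
\[
\partial_j(b_j\cdot y_t)=\ob'\sum_{k\ne j}c_{jk}\,\partial_ty_k+O(K^{-1+}\fc).
\]
By \eqref{yeq} again, $(d_j-d_k)\partial_ty_k=\partial_jy_k+O(K^{-1+}\fc)$. We insert this
and integrate by parts along the $j$-characteristic, back to $\zeta=\zeta_+$ or to $t=0$.
With \eqref{pump} and \eqref{H1}, this yields
\[
\fc\lesssim K_+^2A_++K^{1+}\sup|y|+K^{-1+}\fc .
\]
Since $y$ vanishes at $t=0$, we have $\sup|y|^3\lesssim\fc\,\sup\|y\|^2$, and
$\|y\|\lesssim\fn+\fc^2$ by \eqref{line2}. It follows that
$\fc\lesssim K_+^2A_++K^{8/5}\fn$. As $A_+\le\fn\le4A$, this implies \eqref{cbd} and
closes the continuity argument.
\end{proof}

Consequently, as long as $\fn\le4A$, equation \eqref{phi} can be written
\begin{equation}\label{phi2}
\varphi_\zeta+\big(\oJ D(\ob)\varphi\big)_t=\ob'N\varphi+R,\qquad\|R\|\le K^{-1+}\fn .
\end{equation}

\begin{lemma}\label{L:bump}
The solution $u^0$ exists on $[0,1]$, with $\fn\lesssim A_+$. Suppose that $m<m_*$, that
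$u^m$ exists on $[0,1]$ with $\fn\le3A$, and that $\|\varphi(\zeta_m)\|<A$. Then $u^{m+1}$
exists on $[0,1]$ with $\fn\le3A$, and $\|\varphi(\zeta)\|\le(1+o(1))A$ for
$\zeta\ge\zeta_m$.
\end{lemma}

\begin{proof}
For $u^{m+1}$, we apply \eqref{energy} to \eqref{phi2}, starting from $\zeta_m$. As long
as $\fn\le4A$, we find $\|\varphi\|\le e^{2g\varepsilon}(1+K^{-1+})A$. Hence $\fn\le3A$
for all $\zeta$. Lemmas~\ref{L:C1} and \ref{L:line} then bound $u$, $u_t$, $u_\zeta$ and
$1/J$ for $\zeta\ge\zeta_+$, independently of $T$. For $\zeta\le\zeta_+$ the solution is
that of $u_0$. The continuation criterion applies. For $u^0$ we argue in the same way,
starting from $\zeta_+$.
\end{proof}

\subsection{Global estimates: the preamplified signal}

We now consider a solution $u^m$ which exists on $[0,1]$ with $\fn\le3A$, and we take
$\zeta_+\le\zeta\le2L$. Then $y=0$ for $t\ge\frac12$. We put
$Q=\|q\|_1+\|\tilde q\|_1+\Lambda\fc^3$.

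\begin{lemma}\label{L:upper}
One has $\cM\fs\lesssim K^{33/20}E$ and $\cM Q\lesssim(\cM+K^{-6})E$.
\end{lemma}

\begin{proof}
{\bf 1.} {\it High frequencies are not amplified.} Let $Z=\int_0^t\varphi$. Integrating
\eqref{phi} in $t$ gives $\|Z_\zeta+D\varphi\|\lesssim\Lambda\|Z\|+K^{-1+}\fn$. Define the
matrix $N^\circ$ by $N^\circ_{jk}=N_{jk}/(d_k-d_j)$ for $j\ne k$ and $N^\circ_{jj}=0$, so
that $N+DN^\circ-N^\circ D=0$. By \eqref{phi2} and \eqref{pump}, the function
$\Psi=\varphi+\ob'N^\circ Z$ satisfies
\[
\big\|\Psi_\zeta+(\oJ D(\ob)\Psi)_t\big\|\le K^{1+}\|Z\|+K^{-1+}\fn .
\]
By Lemma~\ref{L:S}(iv), $\|Z\|\lesssim\fs+K^{-11/10}\fn$. Therefore \eqref{energy} and
\eqref{H2} give
\begin{equation}\label{nbd}
\fn\lesssim A_++K^2\fs,\qquad\text{and hence}\qquad\fn^2\lesssim E+K^2\fs\,\fn .
\end{equation}
By \eqref{line2}, $\|Y\|\lesssim\|Z\|+\fc^2$. Combining this with \eqref{qbd} and
\eqref{cbd}, we obtain
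\begin{equation}\label{Qbd}
Q\lesssim\fn^2+\Lambda\fs\,\fn\lesssim E+K^2A\,\fs .
\end{equation}

{\bf 2.} {\it Low frequencies.} We apply $S$ to \eqref{phi}. By Lemma~\ref{L:S}(iii), the
commutator with $\oJ$ is $O(|\mu|\,\|S\varphi\|)$. By Lemma~\ref{L:S}(ii) and
\eqref{energy},
\[
\frac d{d\zeta}\big(\cM\|S\varphi\|\big)\le K^{-1+}\cM\|S\varphi\|+C\Omega^{3/2}\cM Q .
\]
Let $\mathfrak p$ be the supremum of $\cM\|S\varphi\|$ on $[\zeta_+,2L]$. Since $\cM$ is
non-increasing, $\cM\fs\le\mathfrak p$. Assumption \eqref{H3} at the level $K_+$ and
\eqref{Qbd} yield
\[
\mathfrak p\lesssim K^{3/5}E+K^{33/20}\big(E+K^{-8}\mathfrak p\big).
\]
Thus $\mathfrak p\lesssim K^{33/20}E$, and the bound on $Q$ follows from \eqref{Qbd}.
\end{proof}

We next follow a single frequency. Let $\omega=K/|d_1-d_2|$. Fix a smooth function $\chi$
equal to $1$ on $[0,\frac12]$ and vanishing near $t=1$, and set
\[
F_j(\zeta)=\int_0^1\chi(t)e^{-i\omega a_j(\zeta)t}\varphi_j(t,\zeta)\,dt,\qquad
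a_j(\zeta)=\exp\int_0^{\ob(\zeta)}d_j(\theta)\lambda'(\theta)\,d\theta .
\]
By (D1), $a_j=1+O(\varepsilon^2)$. By Lemma~\ref{L:S}(v), $|F|\lesssim\|S\varphi\|$. The
size of the seed will be
\[
\sigma=KLE .
\]

\begin{lemma}[The seed]\label{L:seed}
One has $|F(L)|\lesssim\sigma$ and $|F_1(L)|\gtrsim\sigma$.
\end{lemma}

\begin{proof}
On $[\zeta_+,L]$ we have $\ob=0$, $a_j=1$ and $\fn\lesssim A_+$. On the support of $\chi'$
we have $y=0$, so $|\varphi|+|q|\lesssim\Lambda\fc^3$ there. Hence \eqref{phi} gives
\[
\big(e^{i\omega d_j\zeta}F_j\big)'
=i\omega e^{i\omega d_j\zeta}\int\chi\,e^{-i\omega t}q_j\,dt+O(K^{-4}E).
\]
Let $y^0=y(\cdot,\zeta_+)$ and $y^{\rm f}_k(t,\zeta)=y^0_k(t-d_k(\zeta-\zeta_+))$. Since
$\varphi_\zeta+D\varphi_t=q_t$, the bounds \eqref{line2}, \eqref{qbd} and \eqref{cbd} give
$\|y-y^{\rm f}\|\lesssim K^{-5}A_+$. We may thus replace $q$ by $\mathfrak q(y^{\rm f})$,
with an $L^1$ error $O(K^{-4}E)$. Also $|F(\zeta_+)|\lesssim K^{3/5}E=o(\sigma)$ by
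\eqref{H3}. The upper bound follows.

For the lower bound, recall that $y^0$ is supported in $[0,2K^{-2}/a]$. A product
$y^{\rm f}_ky^{\rm f}_l$ with $k\ne l$ vanishes for $\zeta\ge CK^{-2}$, so it contributes
$O(E/K)$ to $e^{i\omega d_1L}F_1(L)$. A square $(y^{\rm f}_k)^2$ contributes its
coefficient in $\mathfrak q_1$ times
\[
i\omega\,e^{i\omega d_k\zeta_+}\Big(\int e^{-i\omega t}(y^0_k)^2\,dt\Big)
\int_{\zeta_+}^Le^{i\omega(d_1-d_k)\zeta}\,d\zeta .
\]
For $k\ne1$ this is $O(E)$. For $k=1$ its modulus is $(1+o(1))\,\omega L\|y^0_1\|^2$,
which is $\gtrsim\sigma$ by \eqref{H2}. The coefficient of $y_1^2$ is not zero, by
Lemma~\ref{L:line}.
\end{proof}

By causality, $F(L)$ does not depend on the pump. Let $\nu=e^{i\omega(d_1-d_2)L}$. We
choose the sign $s$ of the pump so that
\begin{equation}\label{sign}
\big|e^{i\omega d_1L}F_1(L)+s\,\nu\,e^{i\omega d_2L}F_2(L)\big|\ge|F_1(L)|.
\end{equation}

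\begin{lemma}[The amplification]\label{L:amp}
There is $m\le m_*$ such that $u^m$ exists on $[0,1]$ with $\fn\le3A$ and
$A\le\|\varphi(\zeta_m)\|\le(1+o(1))A$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{L:bump}, $u^{m_*}$ then exists on $[0,1]$ with $\fn\le3A$. We
study it on the interval $I=[L,\zeta_{m_*}]$.

{\bf 1.} {\it The equation for $F$.} We differentiate $F_j$ and use \eqref{phi}. Since
$a_j'=a_jd_j(\ob)\mu$, the two terms containing $t\varphi_j$ cancel. In the coupling term
we replace $N(\ob)$ by $N$, and $e^{-i\omega a_jt}\varphi_k$ by
$e^{-i\omega a_kt}\varphi_k$. By Lemma~\ref{L:S}(v), the error is
$O(\Lambda(\varepsilon+K\varepsilon^2)\fs)$. Thus
\[
F_j'=-i\omega a_jd_j(\ob)F_j+\ob'(NF)_j+O\big(KQ+K^{-1+}\fs\big).
\]
Let $\tau_j(\zeta)=d_jL+\int_L^\zeta a_jd_j(\ob)$. The last bound in \eqref{pump} gives
$\omega(\tau_j-d_j\zeta)=O(\varepsilon+K\varepsilon^2)=O(K^{-1+})$. The preamplified
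amplitudes $\widehat F_j=\cM e^{i\omega\tau_j}F_j$ therefore solve
\begin{equation}\label{Fhat}
\widehat F_j'=\ob'\sum_kN_{jk}e^{i\omega(d_j-d_k)\zeta}\widehat F_k
-g|\ob'|\widehat F_j+e_j,\qquad|e|\lesssim K\cM Q+K^{-1+}\cM\fs .
\end{equation}
Each bump multiplies $\cM$ by $e^{-2g\varepsilon}$, so
$\int_I\cM\lesssim h/\varepsilon=L/\Gamma$. By Lemma~\ref{L:upper},
\[
\int_I|e|\lesssim\frac{KLE}\Gamma+K^{13/20+}E\lesssim\frac\sigma\Gamma .
\]
The Hermitian part of the matrix $(N_{jk}e^{i\omega(d_j-d_k)\zeta})$ has norm $g$. Hence
$|\widehat F|'\le|e|$. With Lemma~\ref{L:seed} and \eqref{Fhat}, we obtain
\begin{equation}\label{Fvar}
\sup_I|\widehat F|\lesssim\sigma,\qquad V_1(\widehat F)\lesssim\Gamma\sigma .
\end{equation}

{\bf 2.} {\it An almost constant combination.} Let $\Pi=\widehat F_1+s\nu\widehat F_2$. We
have $\omega(d_1-d_2)=\pm K$. By (D2) and the first part of Lemma~\ref{L:res}, the
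coupling between families $1$ and $2$ cancels the term $-g|\ob'|\Pi$ up to a relative
error $O(\eta)$:
\[
\Pi'=s\nu\sum_{k\ge3}N_{2k}\widehat F_kH_k'+O\big(\eta|\ob'|\sigma+|e|\big),\qquad
H_k(\zeta)=\int_0^\zeta\ob'(\xi)e^{i\omega(d_2-d_k)\xi}d\xi .
\]
The paths $H_k$ have large total variation. However, if $N_{2k}\neq0$, then (D3) and
Lemma~\ref{L:res} give $V_{3/2}(H_k)\le K^{-1/3+}$. By Proposition~\ref{P:LY} and
\eqref{Fvar},
\[
|\Pi(\zeta_{m_*})-\Pi(L)|\lesssim\big(K^{-1/3+}\Gamma+\eta\Gamma+\Gamma^{-1}\big)\sigma
=o(\sigma).
\]

{\bf 3.} {\it Conclusion.} By \eqref{sign} and Lemma~\ref{L:seed},
$|\Pi(\zeta_{m_*})|\gtrsim\sigma\ge E$. Since $2m_*\varepsilon\ge\Gamma$,
\[
|F(\zeta_{m_*})|\gtrsim e^{g\Gamma}E=\exp\big(g\log^3K-20\log^2K\big).
\]
For large $K$ this contradicts $|F|\lesssim\fn\le3A$.
\end{proof}

\subsection{Propagating $H(K)$: proof of Proposition~\ref{P:ind}}

Take the solution $u^m$ of Lemma~\ref{L:amp}. Lemmas~\ref{L:C1} and \ref{L:line} give
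\eqref{H1} and the statements on $J$ and $v$.

\medskip\noindent{\it Proof of \eqref{H2}.}
For $\zeta\le2L$, the boundary terms at $t=1$ in the energy identities for \eqref{phi2}
are $O(\fc^8)$, by \eqref{line2}. Since $\ob=0$ on $[\zeta_m,2L]$, we get
$\|\varphi(2L)\|=(1+o(1))A$. By (D2), the matrix $\operatorname{diag}(1,-1,\dots,-1)N$ is
skew-symmetric. This gives the Manley--Rowe relation
\[
\frac d{d\zeta}\Big(\|\varphi_1\|^2-\sum_{k\ge2}\|\varphi_k\|^2\Big)=O(K^{-1+}A^2).
\]
The bracket is $O(E)$ at $\zeta_+$. Hence $\|\varphi_1(2L)\|^2=(\frac12+o(1))A^2$.

\medskip\noindent{\it Proof of \eqref{H3}.}
Let $G$ solve $G'(\theta)=N(\theta)G(\theta)$, $G(0)=I$, and put
$\Psi=G(\ob)^{-1}\varphi$. Then \eqref{phi} becomes
\[
\Psi_\zeta+D\Psi_t=\big((B_0+tB_1)\Psi\big)_t+G(\ob)^{-1}(q_t+\ob'\tilde q),
\]
where the matrices $B_0,B_1$ depend only on $\zeta$ and are $O(K^{-1+})$. For
$\zeta\le2L$, the support of $y$ has length $O(L)$, so
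$\int|Y||y|\,dt\le\|y\|_1^2\lesssim LA^2$. Hence \eqref{qbd} gives
$Q\lesssim A^2\log^8K$.

Let $x_j$ be the supremum of $\|S_j^-\Psi\|$ on $[\zeta_+,2L]$. We apply $S_j^-$ to the
equation and use Lemma~\ref{L:S}(i)--(iii). Since $\Omega_-=K^{0+}$, we find for
$2\le j\le20$
\[
x_j\lesssim A_++K^{-1+}x_{j-1}
+\big(\Omega_-^{3/2}L+\Omega_-^{1/2}\Gamma\big)A^2\log^8K .
\]
We have $x_1\lesssim A$, $A_+\le A^2$, $\Omega_-L\le1$ and $\log K=\log^2K_-$. Therefore
\[
x_{20}\lesssim K^{-19+}A+K_-^{11/20}(\log K_-)^{22}A^2=o\big(K_-^{3/5}A^2\big).
\]
Since $\Psi=\varphi$ at $\zeta=2L$, this proves \eqref{H3}, and
Proposition~\ref{P:ind}.\hfill$\square$

\subsection{End of the proof}

\noindent{\bf Starting the induction.}
For every large $K$, there is a datum satisfying $H(K)$ whose solution is $o(1)$ in $C^1$.
Indeed, let $\mathcal R$ be the integral curve of $r_1$ through $0$. Fix a non-zero
$\chi_0\in C_c^\infty((1,2))$ and let
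\[
z(t)=c\,\partial_t^{20}\big[\chi_0(t/L)\cos Kt\big],
\]
where $c=K^{-20+}A$ is chosen so that $\|z\|=d_1A$. We prescribe $u=\mathcal R(z(t))$ on
the curve $\dot X=\lambda(\mathcal R(z(t)))$, $X(0)=-2L$. We extend $u$ as a constant
along the lines of speed $\lambda_1(\mathcal R(z(t)))$ through this curve, and by $0$
elsewhere. Since $|z'|\le K^{1+}A$, these lines do not cross for $0\le t\le1$. We obtain a
smooth simple wave whose datum is supported in $\{x>-2L\}$.

On $\zeta=2L$, both $y$ and $\varphi$ equal $(z/d_1,0,\dots,0)+O(z^2)$. This gives
\eqref{H1} and \eqref{H2}. By Lemma~\ref{L:S}(i)--(ii),
$\|S^-\varphi\|\lesssim c\,\Omega_-^{20}+\Omega_-^{1/2}A^2$, which gives \eqref{H3}.

\medskip\noindent{\bf Compactness.}
Fix a large $K_1$, let $K_{i+1}=(K_i)_+$, and define $L_i,A_i$ accordingly. For $M\ge2$,
start from the above datum at the level $K_M$, and apply Proposition~\ref{P:ind} with
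$K=K_{M-1},\dots,K_1$. This gives a classical solution $u_M$ on $[0,1]\times\R$. By
causality,
\[
u_M(t,X_M(t,\zeta))=\ou\big(\ob_M(\zeta)\big)+v_M(t,\zeta),
\]
where $\ob_M$ is a sum of one $K_i$-pump for each $i<M$. The functions $v_M$ are supported
in a fixed bounded set and have Lipschitz norm $O(K_1^{-7})$. The maps
$(t,\zeta)\mapsto(t,X_M)$ are uniformly bi-Lipschitz. For $\zeta\le2L_M$, the function
$v_M$ is the initial simple wave, which tends to $0$.

There are finitely many $K_i$-pumps for each $i$. Along a diagonal subsequence, the $i$-th
pump is eventually independent of $M$, for every $i$. Let $\ob$ be the sum of these
limiting pumps. By Ascoli's theorem, we may assume that $v_M\to v$ and $X_M\to X$. Then
$u_M$ converges uniformly to a conservative solution $u^\sharp$, with
\[
u^\sharp(t,X(t,\zeta))=\ou(\ob(\zeta))+v(t,\zeta),\qquad u^\sharp(0,x)=\ou(\ob(-x)).
\]
Moreover $X(t,0)=0$, and $u^\sharp=0$ for $x\ge0$.

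\medskip\noindent{\bf Regularity.}
By \eqref{pump} and \eqref{interp}, a $K$-pump has $C^\beta$ norm $K^{-(1-\beta)+}$ and
$q$-variation $K^{-(1-1/q)+}$. These bounds are summable over the $K_i$ for all $\beta<1$
and $q>1$, and the sums tend to $0$ as $K_1\to\infty$. Also, $\ob$ is smooth outside
$\zeta=0$. Hence $u^\sharp$ is almost Lipschitz, and
$\|u^\sharp\|_{\alpha,p}\le\delta$ if $K_1$ is large enough.

\medskip\noindent{\bf The second solution.}
Define $u^\flat$ by
\[
u^\flat\big(t,-\zeta+t\lambda(\ob(\zeta))\big)=\ou(\ob(\zeta)).
\]
Since $|\mu|\le\frac12$, this change of variables is bi-Lipschitz for $t\le1$. The
function $u^\flat$ is the uniform limit of the smooth simple waves obtained by keeping
finitely many pumps. It has the same datum and the same regularity bounds as $u^\sharp$,
and $y(u^\flat)=0$ everywhere.

On the other hand, let $M>i$. By \eqref{H1}, \eqref{H2} and \eqref{line2}, the function
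$y(u_M)$ has $L^2$ norm at least $A_i/3$ on the segment $\zeta=2L_i$, $0\le t\le2L_i/a$.
This passes to the limit. Thus $y(u^\sharp)\ne0$ at arbitrarily small times, and
Theorem~\ref{T:main} is proved.\hfill$\square$

\section{Proof of Theorem~\ref{T:MHD} and of Remarks~\ref{R:other} and \ref{R:3}}
\label{S:appl}

\subsection{A class of wave equations}

Consider, for $U,V\in\R^2$, the system
\begin{equation}\label{wave}
U_t=V_x,\qquad V_t=\big(\nabla W(U)\big)_x .
\end{equation}

\begin{lemma}\label{L:W}
Suppose that $W$ is even in $U_2$ and that, at a point where $U_2=0$,
\[
0<W_{11}<W_{22},\qquad W_{122}\ne0,\qquad W_{111}\ne0 .
\]
Then \eqref{wave} satisfies {\rm(D1)--(D3)} at this point.
\end{lemma}

\begin{proof}
Write $W_{11}=c^2$ and $W_{22}=C^2$, with $0<c<C$. By parity,
$W_{12}=W_{112}=W_{222}=0$. We number the speeds as
$(\lambda_1,\dots,\lambda_4)=(c,-C,-c,C)$. Let $p_1=p_3=(1,0)$ and $p_2=p_4=(0,1)$. Then
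$r_j=(p_j,-\lambda_jp_j)$ and $\ell_j=\frac12(p_j,-p_j/\lambda_j)$, so that
\[
\ell_j\cdot D^2f(r_k,r_l)=\frac{D^3W(p_j,p_k,p_l)}{2\lambda_j}.
\]
Since $r_j\cdot\nabla\lambda_j=\ell_j\cdot D^2f(r_j,r_j)$, (D1) holds. With
$\beta=W_{122}$, we find $N_{13}=N_{31}=0$ and
\[
N_{12}=\frac\beta{2c(C+c)},\quad N_{21}=\frac\beta{2C(C+c)},\quad
N_{23}=\frac\beta{2C(C-c)},\quad N_{32}=-\frac\beta{2c(C-c)} .
\]
Thus $N_{12}N_{21}>0>N_{23}N_{32}$. Multiplying each $r_j$ by a factor $s_j\neq0$
multiplies $N_{jk}$ by $s_k/s_j$, so suitable choices of $s_2/s_1$ and $s_3/s_2$ give (D2).
Finally $d_2<d_3<d_1$, which gives (D3).
\end{proof}

\subsection{Magnetohydrodynamics}

We look for solutions of \eqref{MHD} with $\mathbf v=(V_1,V_2,0)$,
$\mathbf B=(b,B_2,0)$ and $P=P_*(\rho/\rho_*)^\gamma$. Let $\tau=1/\rho$. In the mass
coordinate $x$, the equations for classical solutions read
\[
\tau_t=(V_1)_x,\qquad(\tau B_2)_t=b\,(V_2)_x,\qquad
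(V_1)_t=-\big(P+\tfrac12B_2^2\big)_x,\qquad(V_2)_t=b\,(B_2)_x .
\]
The energy equation is a consequence of these. This is \eqref{wave} with
\[
U=(\tau,\tau B_2/b),\qquad W(U)=\frac{\tau P(\tau)}{\gamma-1}+\frac{b^2U_2^2}{2\tau}.
\]
At $u_*$ we have
\[
W_{11}=\frac{\gamma P_*}\tau,\qquad W_{22}=\frac{b^2}\tau,\qquad
W_{122}=-\frac{b^2}{\tau^2},\qquad W_{111}=-\frac{\gamma(\gamma+1)P_*}{\tau^2}.
\]
If $b^2>\gamma P_*$, Lemma~\ref{L:W} and Theorem~\ref{T:main} apply.

We return to the Eulerian variable by $dx_1=\tau\,dx+V_1\,dt$, with $x_1=0$ at the origin.
This change of variables is bi-Lipschitz and is the same at $t=0$ for both solutions. It
maps the classical approximations to classical solutions of \eqref{MHD}, and it preserves
their uniform convergence. The exceptional line borders the constant state, so it remains
straight. The two solutions remain distinct, because they have different ranges.
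Theorem~\ref{T:MHD} follows.\hfill$\square$

\subsection{About Remarks~\ref{R:other} and \ref{R:3}}

The planar elastic string is \eqref{wave} with $\nabla W(U)=T(|U|)U/|U|$. At $U=(r,0)$,
\[
W_{11}=T'(r),\qquad W_{22}=T(r)/r,\qquad W_{122}=(T(r)/r)',\qquad W_{111}=T''(r),
\]
so Lemma~\ref{L:W} applies under the conditions of Remark~\ref{R:other}. Plane waves of
Maxwell's equations with $\mathbf D=(1+|\mathbf E|^2)\mathbf E$ and $\mathbf B=\mathbf H$
obey the same system. Here $U=(D_2,D_3)$, $V=(-H_3,H_2)$, and $T$ is the inverse of
$e\mapsto e+e^3$; the conditions hold for every $r>0$.

In both cases $|U|$, and hence $\lambda_4$, is constant along the integral curves of
$r_4$. So $u^\flat$ is stationary in the frame of the front. For $0\le t_0<1$, the
function equal to $u^\flat$ until $t_0$ and to $u^\sharp(t-t_0)$ afterwards is a weak
solution conserving all entropies. These solutions are pairwise distinct.

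For Remark~\ref{R:3}, note that when $n=3$, (D2) reduces to $N_{12}N_{21}>0$ and (D3) is
void. The flux
\[
f(u)=\big(-u_1+\tfrac12u_1^2+u_2u_3,\ -2u_2-u_1u_3,\ u_3^3\big)
\]
has $N_{12}=N_{21}=1$ and $r_1\cdot\nabla\lambda_1=1$ at $0$, and
$r_3\cdot\nabla\lambda_3$ changes sign across $u_3=0$. Every smooth flux close to it in
$C^2$ therefore satisfies (D1)--(D3) at some state near $0$.

\section{Appendix}

\subsection{Proof of Lemma~\ref{L:S}}

We have $S_j=S_1^j$, the kernel of $S_1$ has integral at most $1$, and
$(1+\Omega^{-1}\partial_t)S_1=\mathrm{Id}$. This gives (i). For $j\ge2$ the kernel of
$S_j$ vanishes at $0$, has $L^2$ norm $O(\Omega^{1/2})$, and its derivative has $L^2$ norm
$O(\Omega^{3/2})$. This gives (ii). For (iii), differentiate the identity
$S_j(tz)=tS_jz-j\Omega^{-1}S_{j+1}z$ and use (i). Summing (i) over $j$ and integrating
yields
\[
\int_0^tz=\int_0^tSz+\Omega^{-1}\sum_{j=1}^{20}S_jz,
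\]
whence (iv). For (v), write $z=(1+\Omega^{-1}\partial_t)^{20}Sz$ and integrate by parts.
There are no boundary terms, since $Sz$ vanishes to order $20$ at $t=0$.

\subsection{Proof of Lemma~\ref{L:line}}

Below, $c_1,\dots,c_4$ are smooth vector-valued functions of $\ob$.

\medskip\noindent{\bf 1.} {\it The state.}
At $t=0$ we have $y=0$ and $\theta=\ob$. By \eqref{yeq}, $|y|\le\fc$ and
$|\theta-\ob|+|\theta_t|\lesssim\fc^2$. Hence $|v|+|v_t|\lesssim\fc$, and $v$ is a linear
function of $y$, with coefficients depending on $\ob$, up to $O(\fc^2)$. Put
\[
\Phi=\lambda(u)v-f(u)+f(\ou(\ob))=\big(\lambda(\ob)-Df(\ou(\ob))\big)v+O(|v|^2).
\]
Then
\begin{equation}\label{Phi}
\ell_j(\ob)\cdot v=d_j(\ob)\varphi_j+O(|v|^2)\quad(j<n),\qquad
\ell_n(\ob)\cdot\Phi=O(|v|^2).
\end{equation}
This and the normalization of $y$ give the first part of \eqref{line2}. Where $y=0$, we
have $v=(\theta-\ob)r_n(\ob)+O(\fc^4)$, which gives the second part.

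\medskip\noindent{\bf 2.} {\it The Jacobian.}
Let $w_j=\ell_j(u)\cdot u_t$ for $j<n$, and $\Theta=\ell_n(u)\cdot u_\zeta$. By
\eqref{char},
\[
u_t=\sum_{j<n}w_jr_j(u),\qquad u_\zeta=\Theta\,r_n(u)-J\sum_{j<n}d_j(u)w_jr_j(u).
\]
By Step 1, $w$ is a linear function of $y_t$, with coefficients depending on $\ob$, up to
$O(\fc^2)$. From \eqref{cons}, and from the $\zeta$-derivative of $\ell_n(u)\cdot u_t=0$,
we get
\begin{align*}
J_t&=-(r_n\cdot\nabla\lambda)\,\Theta+J\sum_{j<n}d_j(u)(r_j\cdot\nabla\lambda)\,w_j,\\
\Theta_t&=\big(D\ell_n(u)u_t\big)\cdot u_\zeta-\big(D\ell_n(u)u_\zeta\big)\cdot u_t .
\end{align*}
This is a linear system for $(J,\Theta)$ with bounded coefficients and initial value
$(1,\ob')$. Hence $|J|+|\Theta|\lesssim\Lambda$. Since
$r_n\cdot\nabla\lambda=O(\varepsilon+\fc)$ by (D1), it follows that $J=1+o(1)$.

The second equation now reads $\Theta_t=\Theta\,c_1\cdot y_t+O(\Lambda\fc^2)$, so
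$\Theta=\ob'(1+c_1\cdot y)+O(\Lambda\fc^2)$. Inserting this in the first equation gives
$J_t=-\mu+O(\Lambda\fc)$, and \eqref{line1} follows. At the next order,
\[
(J-\oJ)_t=\ob'c_2\cdot y+\oJ c_3\cdot y_t+O(\Lambda\fc^2).
\]
Integrating in $t$, we obtain
\begin{equation}\label{dJ}
J-\oJ=\oJ c_3\cdot y+\ob'c_4\cdot Y+O(\Lambda\fc^2).
\end{equation}
When $\ob=0$, $c_3\cdot y=\sum_jd_j^2\,(r_j\cdot\nabla\lambda(0))\,y_j$.

\medskip\noindent{\bf 3.} {\it The equation.}
By \eqref{cons},
\[
(Jv)_t+\Phi_\zeta=\big(Df(\ou(\ob))-\lambda(u)\big)\,\ob'\,r_n(\ob),
\]
and the right-hand side is parallel to $r_n(\ob)$. Multiplying by $\ell_j(\ob)$ gives
\[
\partial_\zeta\varphi_j+\big(J\,\ell_j(\ob)\cdot v\big)_t=\ob'\,\ell_j'(\ob)\cdot\Phi .
\]
This is \eqref{phi}, with
\[
q_j=-(J-\oJ)\,d_j(\ob)\varphi_j-J\big(\ell_j(\ob)\cdot v-d_j(\ob)\varphi_j\big),\qquad
\tilde q_j=\big(\ell_j'(\ob)\cdot r_n(\ob)\big)\,\ell_n(\ob)\cdot\Phi .
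\]
The bounds \eqref{qbd} follow from \eqref{Phi}, \eqref{dJ}, \eqref{line1} and
$|v|\lesssim|y|+\fc^2$.

If $\zeta\le L$, then $\ob=\ob'=0$ and $v=\sum_kd_ky_kr_k(0)+O(\fc^2)$. So $q$ is a
quadratic function of $y$ up to $O(\Lambda\fc^3)$. To find the coefficient of $y_1^2$,
take $v=v_1r_1$ with $v_1=d_1y_1$. To second order,
\[
(J-1)d_1\varphi_1=d_1(r_1\cdot\nabla\lambda)\,v_1^2,\qquad
\ell_1\cdot v-d_1\varphi_1
=-d_1\big(r_1\cdot\nabla\lambda-\tfrac12r_1\cdot\nabla\lambda_1\big)v_1^2 .
\]
Hence $q_1=-\frac12d_1(r_1\cdot\nabla\lambda_1)v_1^2$, as claimed.

\begin{thebibliography}{99}

\bibitem{BDL} A.~Bressan and C.~De Lellis. A remark on the uniqueness of solutions to
hyperbolic conservation laws. {\em Arch. Ration. Mech. Anal.}, 247, 2023.

\bibitem{BG} A.~Bressan and G.~Guerra. Unique solutions to hyperbolic conservation laws
with a strictly convex entropy. arXiv:2305.10737.

\bibitem{BMV} A.~Bressan, E.~Marconi, and G.~Vaidya. Uniqueness domains for $L^\infty$
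solutions of $2\times2$ hyperbolic conservation laws. {\em Arch. Ration. Mech. Anal.},
249, 2025.

\bibitem{CVY} R.~M. Chen, A.~F. Vasseur, and C.~Yu. Non-uniqueness for continuous
solutions to 1D hyperbolic systems. arXiv:2407.02927.

\bibitem{CFK} J.~Cheng, C.~Faile, and S.~G. Krupa. The unique limit of the Glimm--Lax
construction for Sobolev data and obstructions to 1-d convex integration.
arXiv:2601.01349.

\bibitem{CP} M.~P. Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the
Navier--Stokes equations from critical data. Preprint, 2025.

\bibitem{CJS} F.~Colombini, E.~Jannelli, and S.~Spagnolo. Non-uniqueness in hyperbolic
Cauchy problems. {\em Ann. of Math.}, 126:495--524, 1987.

\bibitem{Dafermos} C.~M. Dafermos. The second law of thermodynamics and stability.
{\em Arch. Rational Mech. Anal.}, 70:167--179, 1979.

\bibitem{DiPerna} R.~J. DiPerna. Uniqueness of solutions to hyperbolic conservation laws.
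{\em Indiana Univ. Math. J.}, 28:137--188, 1979.

\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as, and D.~Peralta-Salas. H\"older continuous
dissipative solutions of ideal MHD with nonzero helicity. Preprint, 2025.

\bibitem{FLS} D.~Faraco, S.~Lindberg, and L.~Sz\'ekelyhidi. Bounded solutions of ideal MHD
with compact support in space-time. {\em Arch. Ration. Mech. Anal.}, 239:51--93, 2021.

\bibitem{GO} A.~A. Galeev and V.~N. Oraevskii. The stability of Alfv\'en waves.
{\em Soviet Phys. Dokl.}, 7:988, 1963.

\bibitem{GJK} S.~S. Ghoshal, A.~Jana, and K.~Koumatos. On the uniqueness of solutions to
hyperbolic systems of conservation laws. arXiv:2007.10923.

\bibitem{GK} V.~Giri and H.~Kwon. On non-uniqueness of continuous entropy solutions to the
isentropic compressible Euler equations. {\em Arch. Ration. Mech. Anal.}, 245, 2022.

\bibitem{Glass} O.~Glass. $2\times2$ hyperbolic systems of conservation laws in classes of
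functions of bounded $p$-variation. arXiv:2405.02123.

\bibitem{Hormander} L.~H\"ormander. {\em Lectures on nonlinear hyperbolic differential
equations}. Springer, 1997.

\bibitem{JMR} J.-L. Joly, G.~M\'etivier, and J.~Rauch. A nonlinear instability for
$3\times3$ systems of conservation laws. {\em Comm. Math. Phys.}, 162:47--59, 1994.

\bibitem{Krupa} S.~G. Krupa. The computational ansatz for convex integration of hyperbolic
systems and a resolution of the Strong Trace Conjecture. arXiv:2609.09353.

\bibitem{MR} A.~Majda and R.~Rosales. Resonantly interacting weakly nonlinear hyperbolic
waves I. A single space variable. {\em Stud. Appl. Math.}, 71:149--179, 1984.

\bibitem{MQ} S.~Mao and P.~Qu. An Onsager-type theorem for the compressible Euler
equations. arXiv:2610.41499.

\bibitem{LCYoung} L.~C. Young. An inequality of the H\"older type, connected with
Stieltjes integration. {\em Acta Math.}, 67:251--282, 1936.

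\bibitem{RYoung} R.~Young. Exact solutions to degenerate conservation laws.
{\em SIAM J. Math. Anal.}, 30:537--558, 1999.

\end{thebibliography}
\end{document}
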